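\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title{Frobenius Structure and Fields of Definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In this note we prove that an irreducible differential equation with a
Frobenius structure at infinitely many primes has no transcendental
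moduli. If $X$ is a smooth variety over $\Qbar$, any such equation on
$X_\bC$ is defined over $\Qbar$. This is a case of a criterion valid
for all holonomic $\cD$-modules, in any dimension and with arbitrary
singularities: the simple constituents of the module descend to an
algebraically closed subfield exactly when its $p$-supports do.

Crew \cite{crew} showed that a rigid equation on an open subset of
$\mathbb{P}^1$ has a Frobenius structure, under natural local
assumptions. Esnault and Groechenig \cite{eg} obtained Frobenius
structures for rigid connections on projective varieties, and Xu and
Yi \cite{xy} have since treated further rigid connections. The literal
converse is false, because Picard--Fuchs equations usually have
accessory parameters. However, the Bombieri--Dwork conjecture asserts
that equations with nilpotent $p$-curvature for almost all $p$ come
from geometry. It therefore predicts that their accessory parameters
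are algebraic.

Dwork \cite{dwork} proved this for scalar operators on the line all of
whose singular points, including the apparent ones, are prescribed. In
that situation the nilpotent locus modulo $p$ is finite. For general
connections it has positive dimension, since every Frobenius pullback
has vanishing $p$-curvature. When $X$ is projective, one can get around
this by playing the properness of the Hitchin map in characteristic
$p$ \cite{lp,langer} against the affineness of the character variety.
That argument depends on moduli spaces and on monodromy, which does
not determine an irregular equation.

Our method is algebraic. We regard a $\cD$-module over the large field
as a $\cD$-module over the small one, and show that its dimension can
be read off modulo $p$ (theorem 1). The proof combines the comparison
between characteristic varieties and $p$-supports \cite{bitoun,vdb}
with a noncommutative form of a lemma of Hochster and Roberts
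\cite{hr}. The descent criterion (theorem 2) and the statement about
Frobenius structures (theorem 3) follow. We also find that the number
of independent invariants of the $p$-curvature is the same for almost
all $p$.

The last section is independent of the others and concerns solutions.
It proves the Andr\'e--Christol conjecture for hypergeometric equations
with maximally unipotent monodromy at every algebraic point below an
explicit height (theorem 4).

Neither conjecture is proved here in full. We do not show that the
equations of theorem 3 come from geometry, and theorem 4 says nothing
about points of large height.

\section{The $p$-Support of a Family}
\label{sec:support}

Fix an algebraically closed field $k$ of characteristic zero, an
extension field $K$, and a smooth connected $k$-variety $X$ of
dimension $n$. Write $\cD=\cD_X$. For a coherent $\cD$-module $N$, let
$d(N)$ be the dimension of its characteristic variety. If $N\ne0$ then
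$d(N)\ge n$, and equality means that $N$ is holonomic.

Let $M$ be a nonzero coherent $\cD\otimes_kK$-module. It is also a
quasi-coherent $\cD$-module, and we set
\[
  d_k(M)=\max\{d(N): N\subset M\text{ a coherent $\cD$-submodule}\}.
\]
The maximum is attained by any $N$ that spans $M$ over $K$. Indeed
every other coherent submodule lies in a finite sum $\sum c_iN$ with
$c_i\in K$, and this is a quotient of a direct sum of copies of $N$.

To reduce modulo $p$ we need a \textit{model} of $M$. This consists of
a finitely generated subring $A\subset k$, a model $X_A$ of $X$, a
finitely generated $A$-algebra $R$ with an embedding
$R\otimes_Ak\subset K$ over $k$, and a coherent
$\cD_A\otimes_AR$-module $\cM$ with $\cM\otimes_RK=M$. Here $\cD_A$ is
the sheaf of differential operators without divided powers, i.e.\ the
enveloping algebra of the tangent sheaf of $X_A/A$. We require:

\begin{description}
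\item[C1] $X_A$ and $\Spec R$ are smooth over $A$, with geometrically
  integral fibers.
\item[C2] $\cM$ is flat over $R$.
\end{description}

A model is obtained by spreading out a presentation of $M$ and then
localizing $A$ and $R$. For \textbf{C2} one uses generic flatness,
which is recalled in the proof of lemma \ref{lem:flat}. Note that
\textbf{C2} implies $\cM\otimes_Ak\subset M$.

Let $v$ be a closed point of $\Spec A$. Its residue field $\kappa$ is
finite, say of characteristic $p$, and a subscript $v$ will denote
$-\otimes_A\kappa$. The center $\cZ_v$ of $\cD_v$ is the algebra of
functions on $T^*X'_v$, where $X'_v$ is the Frobenius twist, and
$\cD_v$ is finite over $\cZ_v$ \cite{bmr}. In \'etale coordinates
\[
  \cZ_v=\cO_{X'_v}[\partial_1^p,\dots,\partial_n^p].
\]
Following Kontsevich \cite{kontsevich}, the \textit{$p$-support} of a
coherent $\cD_v$-module is its support over $\cZ_v$.

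We define $\Sigma_v\subset T^*X'_v$ to be the zero set of the
annihilator of $\cM_v$ in $\cZ_v$. It has the following meaning. Let
$E$ be an algebraic closure of the fraction field of $R_v$, and let
$\Lambda_v\subset T^*X'_v\otimes E$ be the $p$-support of
$\cM_v\otimes_{R_v}E$. By \textbf{C2} this module has the same
annihilator in $\cZ_v$ as $\cM_v$. Hence $\Sigma_v$ is the smallest
closed subset defined over $\kappa$ that contains $\Lambda_v$.

The first lemma is the point of the argument. The quotient appearing
in it is in general not finitely generated over $\cD_A$, and the
variables $s_i$ do not act on it. The proof is modelled on that of
\cite[Lemma 8.1]{hr}.

\begin{lemma}\label{lem:flat}
  Let $A$ be a noetherian domain, $X_A$ a smooth $A$-scheme of finite
  type, and $s_1,\dots,s_m$ central variables. Suppose $P$ is a
  coherent $\cD_A[s_1,\dots,s_m]$-module and $P_0\subset P$ is a
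  coherent $\cD_A$-submodule. Then $P/P_0$ becomes flat over $A$ after
  inverting one nonzero element of $A$.
\end{lemma}
\begin{proof}
  We may assume $X_A$ is affine. Put $D_i=\cD_A[s_1,\dots,s_i]$. The
  graded ring of $D_i$ for the order filtration is a finitely
  generated commutative $A$-algebra, so $D_i$ is noetherian. If $Q$ is
  a finitely generated $D_i$-module with a good filtration, the usual
  generic flatness theorem makes $\gr Q$ flat after one localization
  of $A$. Then $Q$ is flat too, since flatness is preserved by
  extensions and increasing unions.

  Let $P_i=D_iP_0$. The preceding remark applies to $P/P_m$, so it
  remains to treat $P_i/P_{i-1}$ for $1\le i\le m$. The modules
  \[
    F_j=P_{i-1}+s_iP_{i-1}+\dots+s_i^jP_{i-1}
  \]
  are finitely generated over $D_{i-1}$, and their union is $P_i$.
  Multiplication by $s_i$ induces $D_{i-1}$-linear surjections
  \[
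    F_1/F_0\to F_2/F_1\to F_3/F_2\to\cdots.
  \]
  Since $F_1/F_0$ is noetherian, all but finitely many of these are
  isomorphisms. A single localization of $A$ therefore makes every
  $F_j/F_{j-1}$ flat, and then $P_i/P_{i-1}$ is flat.
\end{proof}

The second lemma is known (cf.\ \cite{bitoun,vdb}), and we include the
short proof.

\begin{lemma}\label{lem:rees}
  The $p$-support and the characteristic variety of a coherent
  $\cD_v$-module $N$ have the same dimension.
\end{lemma}
\begin{proof}
  We may assume $X_v$ is affine with \'etale coordinates. The Rees
  ring of $\cD_v$, with parameter $\tau$, is finite over the central
  polynomial ring
  $\cO_{X'_v}[\tau,\tau^p\partial_1^p,\dots,\tau^p\partial_n^p]$. Let
  $Y$ be the support, over this ring, of the Rees module of a good
  filtration on $N$.

  The part of $Y$ where $\tau\ne0$ is the product of the $p$-support
  with $\mathbb{G}_m$. No component of $Y$ is contained in $\tau=0$,
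  as the Rees module has no $\tau$-torsion. Every component meets
  $\tau=0$, as it is stable under the contracting action of
  $\mathbb{G}_m$ given by the grading. So $Y\cap\{\tau=0\}$ has the
  same dimension as the $p$-support. It is also the support of
  $\gr N$, which is the image of the characteristic variety under a
  finite map.
\end{proof}

\begin{thm}\label{thm:dimension}
  For any model of $M$ there is a dense open subset of $\Spec A$ at
  every closed point $v$ of which
  \[
    \dim\Sigma_v=d_k(M).
  \]
\end{thm}
\begin{proof}
  Choose a coherent $\cD_A$-submodule $\cN\subset\cM$ with
  $R\cN=\cM$. As $k$ is flat over $A$, the module $N=\cN\otimes_Ak$ is
  contained in $M$. It spans $M$ over $K$, so $d_k(M)=d(N)$.

  Write $R$ as a quotient of $A[s_1,\dots,s_m]$. By lemma
  \ref{lem:flat} we may assume that $\cM/\cN$ is flat over $A$. Then
  $\cN_v\to\cM_v$ is injective for every $v$. Its image generates
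  $\cM_v$ over $R_v$, and $R_v$ commutes with $\cZ_v$. The two modules
  therefore have the same annihilator in $\cZ_v$. In other words
  $\Sigma_v$ is the $p$-support of $\cN_v$, and lemma \ref{lem:rees}
  gives $\dim\Sigma_v=d(\cN_v)$.

  Finally choose a good filtration on $\cN$. After a further
  localization, $\gr\cN$ is flat over $A$ and the fibers of its
  support over $\Spec A$ all have the same dimension. By flatness the
  induced filtrations on $N$ and $\cN_v$ have graded modules
  $(\gr\cN)\otimes_Ak$ and $(\gr\cN)_v$. Thus $d(\cN_v)=d(N)$.
\end{proof}

\section{Descent Theorems}
\label{sec:descent}

We keep the notation of the last section. For holonomic $M$, the
condition $\dim\Sigma_v=n$ says that $\Lambda_v$ lies in an
$n$-dimensional variety defined over the finite field $\kappa$.
Informally, the $p$-support does not move with the parameters.

\begin{thm}\label{thm:descent}
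  Let $M$ be a nonzero holonomic $\cD$-module on $X_K$, with a given
  model. The following are equivalent.
  \begin{enumerate}
  \item[(a)] Every simple constituent of $M$ is $L\otimes_kK$ for a
    holonomic $\cD$-module $L$ on $X$.
  \item[(b)] $\dim\Sigma_v=n$ at all closed points of a dense open
    subset of $\Spec A$.
  \item[(c)] $\dim\Sigma_v=n$ at a Zariski dense set of closed points
    of $\Spec A$.
  \item[(d)] $M$ is a quotient of $N\otimes_kK$ for a holonomic
    $\cD$-module $N$ on $X$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $N\subset M$ be a coherent $\cD$-submodule spanning $M$.

  Assume (a). A composition series of $M$ induces a finite filtration
  on $N$. Each graded piece is a coherent submodule of a direct sum of
  copies of a holonomic module, hence is holonomic. So $d_k(M)=n$, and
  (b) follows from theorem \ref{thm:dimension}.

  Clearly (b) implies (c). If (c) holds, theorem \ref{thm:dimension}
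  gives $d(N)=n$, and the surjection $N\otimes_kK\to M$ proves (d).

  Finally, if $L$ is simple and holonomic, its endomorphisms form a
  finite-dimensional division algebra over $k$, which must be $k$. By
  the density theorem $L\otimes_kK$ is then simple. Thus a composition
  series of a holonomic module remains one after extension of scalars,
  and (d) implies (a).
\end{proof}

One cannot conclude that $M$ itself descends. For $s$ transcendental
over $k$, the rank two connection with solutions $1$ and
$\log x+s\log(1-x)$ satisfies (a) but is not defined over $k$.

Theorem \ref{thm:descent} applies to the modules considered in
\cite{kontsevich}, whose $p$-supports are the Frobenius twists of the
reductions of one Lagrangian subvariety of $T^*X_K$. Any simple module
of this kind is defined over the algebraic closure of a field of
definition of $X$ and the Lagrangian. No smoothness or multiplicity
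one assumption is needed.

Suppose from now on that $M$ is a vector bundle with an integrable
connection. We choose the model so that $\cM$ is a vector bundle on
$X_A\otimes_AR$. In \'etale coordinates, the element
$\partial_i^p\in\cZ_v$ acts on $\cM_v$ as the $p$-curvature $\psi_i$.

When $k=\Qbar$ we may take $A$ to be a ring of $S$-integers in a
number field. By \textbf{C1}, the completed local ring $\cV$ of $R$ at
the prime $vR$ is a discrete valuation ring of mixed characteristic.
We say that $M$ has a \textit{Frobenius structure at $v$} if, on some
nonempty affine open subset of the formal completion of $X_\cV$, there
is a horizontal isomorphism
\[
  \phi^*\cM[1/p]\simeq\cM[1/p].
\]
Here $\phi$ is a lifting of a positive power of Frobenius, semilinear
over an endomorphism of $\cV$. We do not ask for overconvergence.

\begin{thm}\label{thm:frobenius}
  Let $M$ be a vector bundle with integrable connection on $X_K$. Its
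  irreducible constituents are defined over $k$ in each of the
  following cases.
  \begin{enumerate}
  \item[(i)] For a Zariski dense set of closed points $v$, the
    characteristic polynomials of the $\psi_i$ have coefficients in
    $\cO_{X_v}$. This holds for example if the $p$-curvature is
    nilpotent at these $v$.
  \item[(ii)] $k=\Qbar$ and $M$ has a Frobenius structure at
    infinitely many $v$.
  \end{enumerate}
\end{thm}
\begin{proof}
  In case (i), let $\chi_i$ be the characteristic polynomial of
  $\psi_i$. The element $\chi_i(\partial_i^p)^p$ belongs to $\cZ_v$,
  is monic in $\partial_i^p$, and kills $\cM_v$. So $\Sigma_v$ is
  finite over $X'_v$. It maps onto $X'_v$ because $\cM_v$ is a vector
  bundle. Theorem \ref{thm:descent} now applies.

  In case (ii), shrink the formal scheme so that $\cM$ is free and
  there are \'etale coordinates. The differential of $\phi$ vanishes
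  modulo $v$, so the connection matrices of $\phi^*\cM$ vanish modulo
  $v$. Hence $\nabla(\partial_i)^p$ is zero modulo $v$ on $\phi^*\cM$,
  and the powers of $\nabla(\partial_i)$ tend to zero. This last
  property is shared by commensurable lattices, so the Frobenius
  structure transfers it to $\cM$. Thus each $\psi_i$ is nilpotent at
  the generic point of $X_v\otimes R_v$, and so everywhere. We are
  reduced to case (i).
\end{proof}

In particular, if $X$ is defined over $\Qbar$, only countably many
semisimple connections on $X_\bC$ have nilpotent $p$-curvature for
infinitely many $p$. On an open subset of $\mathbb{P}^1_\bC$, we may
take $k$ to be the algebraic closure of the field generated by the
missing points. A semisimple globally nilpotent connection is then
defined over $k$, with no condition on apparent singularities.

When $M$ does not descend, theorem \ref{thm:dimension} still gives
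information. Let $E_0\subset E$ be the smallest algebraically closed
subfield over which the closed set $\Lambda_v$ is defined, and put
$\nu_v=\trdeg_\kappa E_0$. This is the number of independent
invariants of the $p$-curvature.

\begin{prop}
  For a vector bundle with integrable connection, $\nu_v$ is constant
  on the closed points of a dense open subset of $\Spec A$. Its value
  there is $d_k(M^{\boxtimes m})-mn$, for any positive integer $m$
  that is at least the relative dimension of $R$ over $A$.
\end{prop}
\begin{proof}
  Since $\cM_v$ is a vector bundle, all components of $\Lambda_v$ have
  dimension $n$. The $p$-support of the $m$-th external power is
  $\Lambda_v^m$. By theorem \ref{thm:dimension} it suffices to show
  that the largest transcendence degree of
  $\kappa(\lambda_1,\dots,\lambda_m)$, for points $\lambda_j$ of
  $\Lambda_v$ in a large algebraically closed field, is $mn+\nu_v$.
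  This number is evidently an upper bound.

  Let $F_j$ be the algebraic closure of
  $\kappa(\lambda_1,\dots,\lambda_j)$, and choose $\lambda_{j+1}$ to
  be a generic point over $E_0F_j$ of a component of $\Lambda_v$. Then
  \[
    e_j=jn+\nu_v-\trdeg_\kappa F_j=\trdeg_{F_j}E_0F_j
  \]
  is nonincreasing, and $e_0=\nu_v\le m$. If $e_j>0$, some component
  of $\Lambda_v$ is not defined over $F_j$, and we choose that one.
  Its generic point has transcendence degree at least $n+1$ over
  $F_j$, so $e_{j+1}<e_j$. Hence $e_m=0$.
\end{proof}

\section{Globally Bounded Solutions}
\label{sec:bounded}

Call a power series \textit{globally bounded} if its coefficients lie
in $\cO_F[1/m]$ for some number field $F$ and integer $m\ge1$. The
Andr\'e--Christol conjecture \cite{andre,ll} predicts that a globally
bounded solution of a linear differential equation over $\Qbar(t)$,
expanded at a nonsingular point, is algebraic. Lam and Litt \cite{ll}
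proved this for Picard--Fuchs equations when the initial condition is
a cycle class. We will allow arbitrary initial conditions, for a class
of rigid equations.

Let $a_1,\dots,a_r\in(0,1)$ be rational numbers with common
denominator $N$. With $\theta=t\,d/dt$, put
\begin{equation}\label{eq:hyp}
  L=\theta^r-t(\theta+a_1)\cdots(\theta+a_r).
\end{equation}
For $u\in(\bZ/N\bZ)^\times$ let $d_u$ be the smallest of the
fractional parts $\{ua_i\}$, and set
\[
  \gamma=\frac1{\varphi(N)}\sum_u\sum_{l\ge0}
  \Bigl(\frac1{l+d_u}-\frac1{l+1}\Bigr)
  -\log N-\sum_{p\mid N}\frac{\log p}{p-1}.
\]
We write $z=t/(1-t)$, and $h$ for the absolute logarithmic height.

Fix $t_0\ne0,1$ in a number field $F$, put $z_0=t_0/(1-t_0)$, and let
$y=\sum y_j(t-t_0)^j$ be a solution of $L$ with coefficients in $F$.
The absolute values $|\cdot|_w$ of $F$ extend the usual ones on $\bQ$.
Put $\mu_w=-\log|N|_w+(\log p)/(p-1)$ if $w$ lies over a prime $p$
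dividing $N$, and $\mu_w=0$ otherwise.

The following estimate is standard. For $p\nmid N$ it expresses the
overconvergence of $L$, which is also the hypothesis of \cite{crew}.

\begin{lemma}\label{lem:radius}
  At every place $w$ of $F$,
  \[
    \limsup_j\frac1j\log|y_j|_w\le-\log|t_0|_w+\log^+|z_0|_w+\mu_w.
  \]
\end{lemma}
\begin{proof}
  If $w$ is archimedean, this says that $y$ converges up to the
  nearest of the singular points $0$ and $1$.

  Let $w$ lie over $p$. The equation can be written
  \[
    (N\theta)^ry=z\Bigl(\prod_i(N\theta+Na_i)-(N\theta)^r\Bigr)y.
  \]
  So the vector $Y=((N\theta)^iy)_{0\le i<r}$ satisfies
  $N\theta Y=BY$, where the entries of $B$ lie in $\bZ+\bZ z$. Since
  $\theta z=z(1+z)$, we have $\binom{\theta}{j}Y=G_j(z)Y$, where the
  entries of $N^jj!\,G_j$ are integer polynomials of degree at most
  $j$. Now $t_0^jy_j$ is the first entry of $G_j(z_0)Y(t_0)$. It
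  therefore suffices to prove that the Gauss norms satisfy
  $\limsup\frac1j\log\|G_j\|\le\mu_w$. For $p\mid N$ this follows from
  the integrality just noted.

  Suppose $p\nmid N$. The method of Frobenius gives a fundamental
  matrix $U(t)t^C$ at $0$, with $C$ nilpotent. The entries of $U$ are
  the coefficients of $1,\epsilon,\dots,\epsilon^{r-1}$ in the series
  \[
    \sum_{l\ge0}N^i(l+\epsilon)^i\,
    \frac{(a_1+\epsilon)_l\cdots(a_r+\epsilon)_l}{(1+\epsilon)_l^r}\,t^l .
  \]
  The numbers $(a_i)_l/l!$ lie in $\bZ_p$. Each derivative in
  $\epsilon$ introduces factors $1/(l'+a_i)$ or $1/(l'+1)$ with
  $l'<l$, of absolute value $O(l)$. Hence $U$ converges in the open
  unit disk. So does $U^{-1}$, because $\det U$ is a constant multiple
  of $(1-t)^{-\sum a_i}$. We have
  \[
    G_j=\sum_{i=0}^j\frac{t^iU^{(i)}}{i!}\binom{C}{j-i}U^{-1},
  \]
  and $\binom{C}{j}$ has norm $O(j^{r-1})$. For fixed $\rho<1$ it
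  follows that $G_j$ is $O(j^{r-1})$ on the disk $|t|\le\rho$, which
  is the disk $|z|\le\rho$. As $\deg G_j\le j$, we get
  $\|G_j\|=O(j^{r-1}\rho^{-j})$. Now let $\rho\to1$.
\end{proof}

Next we show that integrality at $p$ forces most coefficients to be
divisible by $p$.

\begin{lemma}\label{lem:gap}
  Let $w$ lie over $p\nmid N$, and let $up\equiv1\pmod N$. Suppose
  $t_0$ and all the $y_j$ are integral at $w$. Then
  $y_j\equiv0\pmod w$ whenever $\{j/p\}>d_u$.
\end{lemma}
\begin{proof}
  Let $\kappa$ be the residue field of $w$, and choose $i$ with
  $\{ua_i\}=d_u$. Then $e=d_up-a_i=\lfloor d_up\rfloor$ is an integer,
  with $e<p$ and $e+a_i\equiv0\pmod p$. Consequently
  \[
    H=\sum_{l=0}^e\frac{(a_1)_l\cdots(a_r)_l}{l!^r}\,t^l
  \]
  is a nonzero solution of $L$ in $\kappa[t]$.

  By \eqref{eq:hyp}, the order of any nonzero solution in
  $\kappa((t))$ is divisible by $p$. Subtracting multiples $ct^{pl}H$
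  one after another, we see that the solutions form a line over
  $\kappa((t^p))$. Now $L$ is a linear endomorphism of the
  $p$-dimensional $\kappa(t^p)$-vector space $\kappa(t)$, and the
  dimension of its kernel is unchanged by extension of scalars. So,
  with $x=t-t_0$, the solutions in $\kappa((x))$ are exactly
  $\kappa((x^p))H$.

  The reduction of $y$ is therefore $g(x^p)H$, where $H$ is a
  polynomial of degree at most $e$ in $x$. Its coefficient of $x^j$
  vanishes if the remainder of $j$ modulo $p$ exceeds $e$.
\end{proof}

It remains to apply the product formula. Collecting prime factors
according to the value of $\{j/p\}$ is a device familiar from
Chudnovsky's work on irrationality measures \cite{chudnovsky}.

\begin{thm}\label{thm:bounded}
  Let $t_0\ne0,1$ be algebraic, of any degree. If
  $h\bigl(t_0/(1-t_0)\bigr)<\gamma$, then $L$ has no nonzero globally
  bounded solution in $\Qbar[[t-t_0]]$.
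\end{thm}
\begin{proof}
  Suppose $y$ is such a solution, with $t_0$ and the $y_j$ in $F$. It
  is not a polynomial, since no $a_i$ is an integer.

  Choose a finite set $T$ of rational primes containing the divisors
  of $N$ and the primes ramified in $F$. Enlarge it so that outside
  $T$ the $y_j$ are integral and $t_0$, $1-t_0$ are units. Let $S$
  consist of the archimedean places of $F$ and those over $T$. We give
  each place the weight $n_w=[F_w:\bQ_w]/[F:\bQ]$.

  As $t_0$ and $z_0$ are units outside $S$, lemma \ref{lem:radius}
  yields
  \begin{equation}\label{eq:loss}
    \sum_{w\in S}n_w\log|y_j|_w\le
    j\Bigl(h(z_0)+\log N+\sum_{p\mid N}\frac{\log p}{p-1}\Bigr)+o(j).
  \end{equation}
  The places outside $S$ make nonpositive contributions. By lemma
  \ref{lem:gap}, those over a prime $p\notin T$ with $up\equiv1$
  contribute at most $-\log p$ in total if
  \[
    \frac j{l+1}<p<\frac j{l+d_u}
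  \]
  for some $l\ge0$. Apply the prime number theorem for arithmetic
  progressions to finitely many of these disjoint intervals, and then
  let their number grow. This gives
  \begin{equation}\label{eq:gain}
    \sum_{w\notin S}n_w\log|y_j|_w\le
    -\frac j{\varphi(N)}\sum_u\sum_{l\ge0}
    \Bigl(\frac1{l+d_u}-\frac1{l+1}\Bigr)+o(j).
  \end{equation}
  For the infinitely many $j$ with $y_j\ne0$, the left sides of
  \eqref{eq:loss} and \eqref{eq:gain} add up to zero. Hence
  $h(z_0)\ge\gamma$, a contradiction.
\end{proof}

The Picard--Fuchs equation of the Dwork family of degree $N$ has
$a_i=i/N$ for $1\le i\le N-1$. Every $d_u$ is then $1/N$, and
\[
  \gamma\ge N-1-2\log N.
\]
So at any given algebraic point $t_0\ne0,1$, the Andr\'e--Christol
conjecture holds for the Dwork equations of all sufficiently large
degrees. For the quintic, Gauss's formula for the digamma function
gives
\[
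  \gamma=\frac\pi2\cot\frac\pi5+\frac{\sqrt5}2\log\frac{1+\sqrt5}2
  =2.700\ldots
\]
This covers all roots of unity $t_0\ne1$, and all points $t_0=a/(a+b)$
where $a$, $b$ and $a+b$ are nonzero integers with $|a|,|b|\le14$.

\end{document}
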